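# Random facets for sphere covering, polytope radii, and the vertex index

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vertices of a regular cross-polytope are the only optimal centers for covering the unit sphere of $\mathbb R^d$ by $2d$ equal caps. This was known for $d\le 4$ and conjectured in general. More generally, we show that $d+k$ caps of radius $\varphi$ can cover the sphere only if $\cos\varphi\le\sqrt k/d$. We confirm the optimal configuration conjectured by Böröczky and Wintsche whenever $k$ divides $d$, and whenever $d\ge(10k)^4$. The proofs select a random index set from the facets of a polytope. The selected indices define a random vertex of the polar polytope, and we derive an exact formula for its second moment. The same approach gives the sharp inequality $R/r\ge d/\sqrt k$ for the circumradius and inradius of a polytope with $d+k$ vertices or facets. It also proves the conjecture of Bezdek and Litvak that the vertex index of the Euclidean ball equals $2d^{3/2}$.

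## 1. Introduction

Covering a sphere by a given number of equal caps is one of the basic extremal problems of discrete geometry. Let $d\ge2$ and let $u_1,\dots,u_N\in\mathbb R^d$ be unit vectors, where $N=d+k$ with $k\ge1$. Closed caps centered at these vectors cover the unit sphere once their angular radius reaches the *covering radius* $\varphi$, given by

$$
\cos\varphi=\min_{\|\theta\|_2=1}\ \max_{i}\ \langle u_i,\theta\rangle . \tag{1.1}
$$

The task is to make $\varphi$ small. The quantity (1.1) also measures how well a polytope with $N$ vertices approximates the ball [18], it limits the constant in the quantitative Steinitz theorem [12], and it is the cosine measure that governs direct search methods in optimization [15].

For $k\le d$ there is a natural candidate for the optimum. Split $\mathbb R^d$ into orthogonal subspaces of dimensions $m_1,\dots,m_k\ge1$, and inscribe a regular simplex in the unit sphere of each. We call the resulting $d+k$ vectors an *orthogonal sum of regular simplices*. It has $\cos\varphi=(m_1^2+\dots+m_k^2)^{-1/2}$. The best choice is the *even* one, in which every $m_\ell$ is $\lfloor d/k\rfloor$ or $\lceil d/k\rceil$. With $\rho$ the remainder of $d$ modulo $k$, the sum of squares is then

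$$
D(d,k)=\frac{d^2}{k}+\frac{\rho(k-\rho)}{k}\le\frac{d^2}{k}+\frac k4 . \tag{1.2}
$$

Böröczky and Wintsche [5] conjectured that this configuration is optimal, that is,

$$
\cos\varphi\le D(d,k)^{-1/2},\qquad 1\le k\le d. \tag{1.3}
$$

The most prominent case is $k=d$, where the candidate is the cross-polytope $\{\pm e_1,\dots,\pm e_d\}$ and the claim reads $\cos\varphi\le1/\sqrt d$. This case is also stated as a conjecture in [4, p. 194] and by Ivanov and Naszódi [12].

The conjecture is classical for $k=1$ and was proved for $k=2$ in [5]. For $k=d$, it is due to Fejes Tóth [10] when $d=3$ and to Dalla, Larman, Mani-Levitska, and Zong [7] when $d=4$. In higher dimensions, the cross-polytope is known to be optimal among centrally symmetric configurations [1, 3] and among positive bases of size $2d$ [17]. Without such assumptions, Tikhomirov [18] showed that $\cos\varphi\le C\sqrt k/d$ for an absolute constant $C$. Ivanov and Naszódi [12] deduced $\cos\varphi\le\sqrt{d+k}/d$ from a theorem of Ball and Prodromou [1], which misses the conjectured value for $k=d$ by a factor $\sqrt2$.

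To bound $\cos\varphi$ from above, one has to find a long vector $x$ with $Ux\le\mathbf 1$, where $U\in\mathbb R^{N\times d}$ has the rows $u_i^T$ and $\mathbf 1$ is the vector of all ones. The longest such vector has the form

$$
x_J=U(J,:)^{-1}\mathbf 1
$$

for a set $J$ of $d$ indices. In other words, $Ux_J$ interpolates $\mathbf 1$ on $J$, and we face an index selection problem. Cortinovis and Kressner [6] treat such problems by Adaptive Randomized Pivoting (ARP). Their method draws one index at a time according to the row norms of a progressively projected matrix. This makes the mean squared error of the resulting oblique projection exactly computable, and some index set must do at least as well as the mean. ARP cannot be applied here, because it ignores the constraint $Ux_J\le\mathbf 1$.

In this work, we draw $J$ from the facets of the convex hull of the $u_i$, with probabilities for which an exact formula also holds. Our main result, Theorem 2.6, writes $\mathbb E\|x_J\|_2^2$ as $d^2/k$ plus nonnegative terms. Consequently,

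$$
\mathbb E\|x_J\|_2^2\ge\frac{d^2}{k}\qquad\text{and}\qquad\cos\varphi\le\frac{\sqrt k}{d}. \tag{1.4}
$$

This proves (1.3) whenever $k$ divides $d$, and in particular for the cross-polytope. By examining the nonnegative terms, we also prove (1.3) for $d\ge(10k)^4$. In both cases the optimum is unique up to an orthogonal transformation. We do not settle (1.3) for the other pairs $(d,k)$, where (1.4) exceeds the conjectured bound by a factor of at most $\sqrt{9/8}$.

Several of our ingredients are known in other settings. The link between ARP, determinantal probabilities, and unbiased interpolation is discussed in [6, 8, 9]. The probabilities that we assign to the vertices $x_J$ are the Wachspress coordinates of the origin [14, 19], and the two moment identities in Lemma 2.4 are classical consequences of the divergence theorem. The relation (2.9) between neighboring vertices is a special case of the one behind the Colin de Verdière matrices of Lovász [16] and Izmestiev [13]. The description of products of simplices by their two-dimensional faces, which we reprove within Lemma 2.7, appears in [20, 21]. We are not aware of an earlier use of these tools for the covering problem.

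Section 2 introduces the pivoting strategy, derives the formula for the second moment, and determines when equality holds in (1.4). The later sections contain the applications. Section 3 treats coverings of the sphere. Section 4 extends the inequality $R\ge dr$ from simplices to arbitrary polytopes. In Section 5, we prove the conjecture of Bezdek and Litvak [2] on the vertex index of the ball.

## 2. Pivoting on the facets of a polytope

In this section, the vectors $u_1,\dots,u_N\in\mathbb R^d$ need not have unit length. We only assume that their convex hull $Q$ contains the origin in its interior, which forces $k=N-d\ge1$. The polar polytope of $Q$ is

$$
P=\{x\in\mathbb R^d: s(x)\ge0\},\qquad s(x):=\mathbf 1-Ux .
$$

The strategy is described in Section 2.1 and analyzed in Section 2.2. Section 2.3 deals with the extremal polytopes.

### 2.1. The pivoting strategy

Subdivide every facet of $Q$ into $(d-1)$-dimensional simplices that have disjoint relative interiors and whose vertices are among the $u_i$. Let $\mathcal T$ be the family of index sets of these simplices.

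For $J\in\mathcal T$, the matrix $U(J,:)$ is invertible because no facet hyperplane passes through the origin. The facet in question lies in the hyperplane $\{y:\langle x_J,y\rangle=1\}$, where $x_J=U(J,:)^{-1}\mathbf 1$. Hence $x_J$ is a vertex of $P$, and every vertex of $P$ arises in this way. The residual $s(x_J)$ is an oblique projection of $\mathbf 1$, as in [6]. It vanishes on $J$, and in our setting it is nonnegative.

For an index set $I$, let $\operatorname{vol}(I)=\det\big(U(I,:)U(I,:)^T\big)^{1/2}$, with $\operatorname{vol}(\emptyset)=1$. We set

$$
\omega(I)=\frac1{\operatorname{vol}(I)}\sum_{J\in\mathcal T,\ J\supseteq I}\operatorname{vol}(J)
$$

if $I$ is contained in a member of $\mathcal T$, and $\omega(I)=0$ otherwise. In the algorithm below, $\dagger$ denotes the pseudoinverse.

---

**Algorithm 2.1.** Randomized pivoting on facets

**Input:** Matrix $U\in\mathbb R^{N\times d}$ and family $\mathcal T$ as above

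**Output:** Index set $J\in\mathcal T$ and vertex $x_J$ of $P$

1. Set $U_0=U$ and $J_0=\emptyset$.
2. For $\ell=1,\dots,d$:
   - Set $\displaystyle p_j=\frac{\|U_{\ell-1}(j,:)\|_2}{d-\ell+1}\cdot\frac{\omega(J_{\ell-1}\cup\{j\})}{\omega(J_{\ell-1})}$ for $j=1,\dots,N$.
   - Draw $j_\ell$ from the distribution $(p_j)$ and set $J_\ell=J_{\ell-1}\cup\{j_\ell\}$.
   - Set $U_\ell=U_{\ell-1}\big(\mathsf{Id}-U_{\ell-1}(j_\ell,:)^\dagger U_{\ell-1}(j_\ell,:)\big)$.
3. Return $J=J_d$ and $x_J=U(J,:)^{-1}\mathbf 1$.

---

**Lemma 2.1.** *Algorithm 2.1 is well defined and returns $J\in\mathcal T$ with probability*

$$
\mathbb P(J)=\frac{|\det U(J,:)|}{d!\,\operatorname{vol}_d(Q)}>0 . \tag{2.1}
$$

*Proof.* Let $I=J_{\ell-1}$. The $j$th row of $U_{\ell-1}$ is the component of $u_j$ orthogonal to the vectors indexed by $I$. Thus $p_j=0$ for $j\in I$. For $j\notin I$, we have $\operatorname{vol}(I\cup\{j\})=\operatorname{vol}(I)\,\|U_{\ell-1}(j,:)\|_2$ and therefore

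$$
p_j=\frac1{d-\ell+1}\cdot\frac{\sum_{J\supseteq I\cup\{j\}}\operatorname{vol}(J)}{\sum_{J\supseteq I}\operatorname{vol}(J)},
$$

with both sums restricted to $\mathcal T$. These numbers add up to one, because each $J\supseteq I$ is counted $d-\ell+1$ times.

The product of the probabilities over all steps telescopes. Summing over the $d!$ orderings of $J$ shows that $\mathbb P(J)$ is proportional to $\operatorname{vol}(J)=|\det U(J,:)|$. Finally, the simplices $\operatorname{conv}(\{0\}\cup\{u_j:j\in J\})$ have volumes $\operatorname{vol}(J)/d!$ and tile $Q$. ∎

**Remark 2.2.** Suppose that $U$ has orthonormal columns, that $\mathcal T$ is replaced by all sets of $d$ indices, and that all volumes and row norms are squared. The Cauchy–Binet formula then gives $\omega(I)=1$ whenever $\operatorname{vol}(I)>0$, and Algorithm 2.1 becomes the ARP algorithm of [6]. We use Algorithm 2.1 as a device for proofs and make no claim about its cost.

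**Example 2.3 (Unrestricted pivots leave the polytope).** Assume that $U^T\mathbf 1=0$ and $U^TU=(N/d)\mathsf{Id}$. The main theorem of [6], applied to the row vector $\mathbf 1^T$, gives $\mathbb E\|s(x_J)\|_2^2=(d+1)N$ for the indices chosen by ARP. This is equivalent to $\mathbb E\|x_J\|_2^2=d^2$. For a regular simplex, every $x_J$ belongs to $P$ and $d^2$ is the correct value. For a regular pentagon, the mean is $4$, although all $x\in P$ satisfy $\|x\|_2^2\le\cos^{-2}(\pi/5)<1.53$.

### 2.2. Analysis

From now on, $J$ has the distribution (2.1). Let $\xi\in\{0,1\}^N$ be the indicator vector of $J$, and put $\Sigma=\mathbb E[x_Jx_J^T]$.

**Lemma 2.4.** *We have*

$$
\mathbb E[x_J]=0,\qquad\mathbb E\big[U^T\xi\,x_J^T\big]=\mathsf{Id}. \tag{2.2}
$$

*In particular, $\mathbb E[s(x_J)]=\mathbf 1$ and $\Sigma$ is positive definite.*

*Proof.* The simplex $F_J=\operatorname{conv}\{u_j:j\in J\}$ has the outer unit normal $n_J=x_J/\|x_J\|_2$, and its hyperplane has distance $1/\|x_J\|_2$ from the origin. Its $(d-1)$-dimensional volume $|F_J|$ thus satisfies

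$$
\frac{|F_J|}{d\,\|x_J\|_2}=\frac{|\det U(J,:)|}{d!},\qquad\text{that is,}\qquad |F_J|\,n_J=d\operatorname{vol}_d(Q)\,\mathbb P(J)\,x_J .
$$

Let $n(y)$ be the outer unit normal at $y\in\partial Q$. The divergence theorem gives $\int_{\partial Q}n(y)\,dy=0$ and $\int_{\partial Q}y\,n(y)^T\,dy=\operatorname{vol}_d(Q)\,\mathsf{Id}$. Since the centroid of $F_J$ is $U^T\xi/d$, these are the two identities (2.2).

If $\Sigma v=0$, then $x_J^Tv=0$ for all $J\in\mathcal T$, and the second identity implies $v=0$. ∎

By Lemma 2.4, the vector $z:=\Sigma^{-1/2}x_J$ satisfies $\mathbb E[z]=0$ and $\mathbb E[zz^T]=\mathsf{Id}$. Hence $\mathbb E\langle u,z\rangle^2=\|u\|_2^2$ for every fixed vector $u$. This is how the lengths of the $u_i$ enter the analysis, without any information about the angles between them.

**Lemma 2.5.** *For all $c\in\mathbb R^d$, $\beta\in\mathbb R$, and $w_1,\dots,w_N>0$,*

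$$
2\operatorname{tr}\Sigma^{-1/2}=\sum_{i=1}^N\Big(w_i\,\mathbb E(\xi_i-\beta)^2+\frac{\|u_i-c\|_2^2}{w_i}\Big)-\sum_{i=1}^Nw_i\,\mathbb E\Big(\xi_i-\beta-\frac{\langle u_i-c,z\rangle}{w_i}\Big)^2 . \tag{2.3}
$$

*Proof.* After the last square is expanded, the right-hand side becomes $2\,\mathbb E\sum_i(\xi_i-\beta)\langle u_i-c,z\rangle$. The terms involving $\beta$ or $c$ have mean zero, because $\sum_i\xi_i=d$ is constant and $\mathbb E[z]=0$. By (2.2), what remains is

$$
2\,\mathbb E\langle U^T\xi,z\rangle=2\operatorname{tr}\big(\mathbb E[U^T\xi\,x_J^T]\,\Sigma^{-1/2}\big)=2\operatorname{tr}\Sigma^{-1/2}. \qquad∎
$$

To state the main result, we introduce

$$
\sigma=\frac dk,\qquad T=(\Sigma/\sigma)^{1/2},\qquad\zeta=\frac{N}{\sqrt{dk}}\Big(\xi-\frac dN\mathbf 1\Big).
$$

Thus $\zeta_i=\sigma^{-1/2}$ for $i\in J$ and $\zeta_i=-\sigma^{1/2}$ for $i\notin J$. It follows that $\mathbf 1^T\zeta=0$ and $\|\zeta\|_2^2=N$. We also use the function

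$$
h(t)=t^2+\frac2t-3=\frac{(t-1)^2(t+2)}{t}\ge0,\qquad t>0 .
$$

**Theorem 2.6.** *Let $c\in\mathbb R^d$, let $U_c$ be the matrix with rows $(u_i-c)^T$, and let $t_1,\dots,t_d$ be the eigenvalues of $T$. Then the vertex returned by Algorithm 2.1 satisfies*

$$
\frac kd\,\mathbb E\|x_J\|_2^2=d+\sum_{j=1}^dh(t_j)+\frac dN\Big(N-\|U_c\|_F^2+\mathbb E\|\zeta-U_cz\|_2^2\Big). \tag{2.4}
$$

*In particular, if $\|u_i-c\|_2\le1$ for all $i$, then*

$$
\mathbb E\|x_J\|_2^2\ge\frac{d^2}{k}. \tag{2.5}
$$

*Proof.* We apply Lemma 2.5 with $\beta=d/N$ and $w_i=N/\sqrt{dk}$ for all $i$. Then $w_i(\xi_i-\beta)=\zeta_i$, and (2.3) becomes

$$
2\operatorname{tr}\Sigma^{-1/2}=\frac{\sqrt{dk}}{N}\Big(N+\|U_c\|_F^2-\mathbb E\|\zeta-U_cz\|_2^2\Big).
$$

Multiplication by $\sqrt\sigma$ turns the left-hand side into $2\operatorname{tr}T^{-1}$ and the prefactor on the right into $d/N$. On the other hand,

$$
\frac kd\,\mathbb E\|x_J\|_2^2=\operatorname{tr}T^2=3d-2\operatorname{tr}T^{-1}+\sum_{j=1}^dh(t_j).
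$$

Combining the two relations gives (2.4). If $\|u_i-c\|_2\le1$ for all $i$, then $\|U_c\|_F^2\le N$, and (2.5) follows. ∎

As in [6], the selection can be derandomized. In each step, one picks an index with $p_j>0$ that maximizes the conditional expectation of $\|x_J\|_2^2$. Under the assumption of (2.5), the resulting vertex satisfies $\|x_J\|_2^2\ge d^2/k$.

### 2.3. Polytopes of product type

We say that $U$ is of *product type* $(m_1,\dots,m_k)$ if the indices $1,\dots,N$ can be partitioned into classes $C_1,\dots,C_k$ of sizes $m_\ell+1\ge2$ such that:

- $\mathcal T$ consists of all sets that omit exactly one index from each class;
- $s_i(x_J)>0$ for all $J\in\mathcal T$ and $i\notin J$.

In this case $m_1+\dots+m_k=d$, and $P$ has the combinatorial structure of a product of simplices.

An orthogonal sum of regular simplices is of product type. Its polar $P$ is the Cartesian product of regular simplices with inradius $1$ and circumradii $m_\ell$, so every vertex of $P$ has squared norm $\sum_\ell m_\ell^2$.

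The next lemma recognizes the product type from the residuals.

**Lemma 2.7.** *Suppose that there is $\lambda>1$ such that $\lambda\le s_i(x_J)\le1.6\,\lambda$ for all $J\in\mathcal T$ and $i\notin J$. Then $U$ is of product type.*

*Proof.* By assumption, every facet of $Q$ contains exactly $d$ of the points $u_i$. Every index belongs to some $J\in\mathcal T$, because $\mathbb E[s_i(x_J)]=1<\lambda$. Hence $P$ is a simple polytope with the $N$ facets $\{s_i=0\}$, and the vertex $x_J$ lies exactly on the facets indexed by $J$.

We first show that every two-dimensional face $\Phi$ of $P$ is a triangle or a quadrilateral. An edge of $\Phi$ is cut out by some facet $i$. The affine function $s_i$ vanishes on this edge and takes values in $[\lambda,1.6\lambda]$ at the other vertices of $\Phi$. So the triangles formed by a fixed edge and a further vertex of $\Phi$ have areas within a factor $1.6$ of each other.

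Suppose that $\Phi$ has at least five vertices. Among all triangles formed by an edge and a further vertex, take one of smallest area. Its vertices are consecutive, because the distance from the line through an edge is smallest at a vertex next to that edge. Choose affine coordinates in which these three vertices are $(0,1)$, $(0,0)$, $(1,0)$, in this order.

Let $a=(a_1,a_2)$ be the vertex following $(1,0)$ and let $b=(b_1,b_2)$ be the vertex preceding $(0,1)$. Then $a\ne b$. Each of the numbers $a_1,a_2,b_1,b_2$ is twice the area of a triangle over one of the two edges at $(0,0)$, so all four lie in $[1,1.6]$. Twice the area of the triangle with vertices $(1,0)$, $a$, $b$ is

$$
(a_1-1)b_2-a_2(b_1-1)\le0.6\cdot1.6<1 .
$$

This contradicts minimality.

Next, fix $J\in\mathcal T$. For $j\in J$, the edge of $P$ that starts at $x_J$ and leaves facet $j$ ends on a facet $\pi_J(j)\notin J$. The sets $\{i\}\cup\pi_J^{-1}(i)$, $i\notin J$, partition the indices into $k$ classes. We claim that an adjacent vertex $J'=(J\setminus\{j\})\cup\{i\}$, where $i=\pi_J(j)$, gives the same partition.

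Clearly $\pi_{J'}(i)=j$. For $l\in J\setminus\{j\}$, consider the two-dimensional face on the facets $J\setminus\{j,l\}$. Going around it, we meet the facets $\pi_J(l),\,j,\,l,\,i,\,\pi_{J'}(l)$ in this order. If the face is a triangle, then $\pi_J(l)=i$ and $\pi_{J'}(l)=j$. If it is a quadrilateral, then $\pi_J(l)=\pi_{J'}(l)\notin\{i,j\}$. This proves the claim.

Since the graph of $P$ is connected, the partition does not depend on $J$. Every $J\in\mathcal T$ omits exactly one index from each class. Moving along an edge exchanges an omitted index for an arbitrary other member of its class, so all such sets occur. Finally, no class is a singleton, because every index belongs to some $J$. ∎

For the product type, we can improve (2.5) by conditioning on all classes but one.

**Proposition 2.8.** *Let $U$ be of product type $(m_1,\dots,m_k)$ and let $\|u_i\|_2\le1$ for all $i$. Then*

$$
\mathbb E\|x_J\|_2^2\ge m_1^2+\dots+m_k^2, \tag{2.6}
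$$

*with equality if and only if the $u_i$ form an orthogonal sum of regular simplices of these dimensions.*

*Proof.* Let $v_j$, $j\in J$, be the columns of $U(J,:)^{-1}$, and put $x^{(\ell)}=\sum_{j\in J\cap C_\ell}v_j$. Then $x_J=\sum_\ell x^{(\ell)}$, so it suffices to prove

$$
\mathbb E\langle x_J,x^{(\ell)}\rangle\ge m_\ell^2,\qquad\ell=1,\dots,k. \tag{2.7}
$$

Write $C=C_\ell$ and $m=m_\ell$, and condition on $I=J\setminus C$. For $i\in C$, let $x_i$ be the vertex belonging to the index set $I\cup C\setminus\{i\}$, and let $q_i>0$ be its conditional probability.

Let $H$ be the orthogonal complement of $\operatorname{span}\{u_j:j\in I\}$, which has dimension $m$. Let $\tilde u_i$ be the orthogonal projection of $u_i$ onto $H$. By (2.1), $q_i$ is proportional to the absolute value of the determinant in $H$ of the vectors $\tilde u_j$, $j\in C\setminus\{i\}$. Cramer's rule therefore gives a relation $\sum_{i\in C}\gamma_i\tilde u_i=0$ with $|\gamma_i|=q_i$.

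For distinct $i,j\in C$, the difference $x_i-x_j$ lies in $H$. Its inner product with $u_l$, $l\in C$, equals $s_j(x_j)$ for $l=j$, equals $-s_i(x_i)$ for $l=i$, and vanishes otherwise. Hence $\gamma_is_i(x_i)=\gamma_js_j(x_j)$. Taking absolute values shows that

$$
\kappa:=q_i\,s_i(x_i)>0 \tag{2.8}
$$

does not depend on $i\in C$. Note that $\kappa=\mathbb E[s_i(x_J)\mid I]$, so $\mathbb E[\kappa]=1$ by Lemma 2.4.

The same inner products show that, at the vertex $x_i$, we have $v_j=(x_i-x_j)/s_j(x_j)=q_j(x_i-x_j)/\kappa$ for $j\in C\setminus\{i\}$. With $\bar x=\sum_{j\in C}q_jx_j$, this yields

$$
x^{(\ell)}=\frac{x_i-\bar x}{\kappa}. \tag{2.9}
$$

By (2.8), $s_i(\bar x)=\kappa$ for all $i\in C$. Therefore

$$
\|x_i-\bar x\|_2\ge\langle u_i,\bar x-x_i\rangle=s_i(x_i)-s_i(\bar x)=\kappa\,\frac{1-q_i}{q_i}.
$$

Using (2.9) and the Cauchy–Schwarz inequality, we arrive at

$$
\mathbb E\big[\langle x_J,x^{(\ell)}\rangle\mid I\big]=\frac1\kappa\sum_{i\in C}q_i\|x_i-\bar x\|_2^2\ge\kappa\sum_{i\in C}\frac{(1-q_i)^2}{q_i}\ge\kappa\,\frac{\big(\sum_i(1-q_i)\big)^2}{\sum_iq_i}=\kappa m^2 .
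$$

Taking the expectation over $I$ proves (2.7).

Suppose that equality holds in (2.6). For every class and every $I$, we then have $q_i=1/(m+1)$, $\|u_i\|_2=1$, and $\bar x-x_i=\kappa m\,u_i$ for all $i\in C$. In particular, $u_i\in H$. Every index outside $C$ belongs to some $I$, so vectors from different classes are orthogonal. For distinct $i,j\in C$,

$$
\kappa m\langle u_j,u_i\rangle=s_j(x_i)-s_j(\bar x)=-\kappa .
$$

Thus $\langle u_i,u_j\rangle=-1/m$, and each class is a regular simplex. The converse was noted before Lemma 2.7. ∎

**Corollary 2.9.** *Let $\|u_i-c\|_2\le1$ for all $i$. Equality holds in (2.5) if and only if $c=0$, $k$ divides $d$, and the $u_i$ form an orthogonal sum of $k$ regular simplices of dimension $d/k$.*

*Proof.* These conditions are clearly sufficient. If equality holds, then (2.4) gives $T=\mathsf{Id}$ and $\zeta=U_cz=\sigma^{-1/2}U_cx_J$ for every $J\in\mathcal T$. So $\langle u_i-c,x_J\rangle$ equals $1$ for $i\in J$ and $-\sigma$ for $i\notin J$.

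The first of these relations implies $\langle c,x_J\rangle=0$ for all $J$. Since $\Sigma$ is invertible, $c=0$. The second relation then says that $s_i(x_J)=N/k>1$ for $i\notin J$. By Lemma 2.7, $U$ is of product type, and Proposition 2.8 gives

$$
\frac{d^2}{k}\ge\sum_{\ell=1}^km_\ell^2\ge\frac{d^2}{k}.
$$

Hence all $m_\ell$ equal $d/k$, and the equality case of Proposition 2.8 applies. ∎

## 3. Covering the sphere by caps

We return to unit vectors $u_1,\dots,u_{d+k}$ with covering radius $\varphi$. If $\cos\varphi\le0$, all upper bounds below hold strictly. If $\cos\varphi>0$, then the origin is interior to $Q$, and (1.1) can be rewritten as

$$
\cos^{-2}\varphi=\max_{x\in P}\|x\|_2^2\ge\mathbb E\|x_J\|_2^2 . \tag{3.1}
$$

### 3.1. The general bound

Theorem 2.6 and Corollary 2.9, applied with $c=0$, give the following result.

**Theorem 3.1.** *The covering radius of $d+k$ unit vectors in $\mathbb R^d$ satisfies*

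$$
\cos\varphi\le\frac{\sqrt k}{d}.
$$

*Equality holds if and only if $k$ divides $d$ and the vectors form an orthogonal sum of $k$ regular simplices of dimension $d/k$.*

For $k=d$, every simplex is a pair of antipodal points.

**Corollary 3.2.** *For any $2d$ unit vectors in $\mathbb R^d$, there is a point $x$ with $\|x\|_2=\sqrt d$ and $\langle u_i,x\rangle\le1$ for all $i$. The smallest radius for which $2d$ equal caps cover the sphere is $\arccos(1/\sqrt d)$, and only the vertices of a regular cross-polytope attain it.*

Theorem 3.1 remains close to (1.3) when $k\le d$ does not divide $d$. With $\vartheta=\rho/k$, we have $d/k\ge1+\vartheta$, and (1.2) gives

$$
\frac{D(d,k)}{d^2/k}\le1+\frac{\vartheta(1-\vartheta)}{(1+\vartheta)^2}\le\frac98 .
$$

For example, in $\mathbb R^5$ the optimal radius for nine caps lies between $66.4^\circ$ and $67.8^\circ$. For ten caps it is $\arccos(1/\sqrt5)\approx63.4^\circ$.

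### 3.2. Few caps

If $k$ is small compared with $d$, a configuration that competes with the conjectured one leaves very little room for the nonnegative terms in (2.4). We show that this forces the product type.

**Theorem 3.3.** *Let $d\ge(10k)^4$. Then the covering radius of $d+k$ unit vectors in $\mathbb R^d$ satisfies $\cos\varphi\le D(d,k)^{-1/2}$. Equality holds if and only if the vectors form the even orthogonal sum of $k$ regular simplices.*

*Proof.* Assume that $\cos\varphi\ge D(d,k)^{-1/2}$. We have to show that the vectors form the even orthogonal sum. Put

$$
\varepsilon=\frac{k}{2\sqrt d}\le\frac1{200k},\qquad\nu=\sqrt{N/d},\qquad e=\zeta-Uz .
$$

By (1.2) and (3.1), every $x\in P$ satisfies

$$
\|x\|_2^2\le\sigma(d+\varepsilon^2)\le\sigma d(1+\varepsilon). \tag{3.2}
$$

The first of these inequalities and (2.4), with $c=0$, give $\sum_jh(t_j)+\nu^{-2}\,\mathbb E\|e\|_2^2\le\varepsilon^2$. We have $h(t)\ge(t-1)^2$ for all $t>0$, and $h(t)\ge(1/t-1)^2$ for $t\ge1/2$. Therefore

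$$
\|T-\mathsf{Id}\|_F\le\varepsilon,\qquad\|T^{-1}\|_2\le1+\varepsilon,\qquad\mathbb E\|e\|_2^2\le\nu^2\varepsilon^2 . \tag{3.3}
$$

*Step 1: the spectral norm of $U$.* Lemma 2.4 implies $U^T\mathbb E[\zeta z^T]=\frac N{\sqrt{dk}}\Sigma^{-1/2}=\nu^2T^{-1}$. Since $\mathbb E[\zeta z^T]=U+\mathbb E[ez^T]$, we obtain

$$
U^TU=\nu^2T^{-1}-U^T\mathbb E[ez^T].
$$

The Cauchy–Schwarz inequality and (3.3) give $\|\mathbb E[ez^T]\|_2\le\nu\varepsilon$. So $\mu=\|U\|_2/\nu$ satisfies $\mu^2\le1+\varepsilon+\mu\varepsilon$, which means that

$$
\|U\|_2\le\nu(1+\varepsilon). \tag{3.4}
$$

*Step 2: the sum $b=U^T\mathbf 1$ of the vectors.* Consider

$$
f=\zeta-\sigma^{-1/2}Ux_J=\zeta-UTz=e+U(\mathsf{Id}-T)z .
$$

By (3.3) and (3.4), $(\mathbb E\|f\|_2^2)^{1/2}\le(2+\varepsilon)\nu\varepsilon$. The vector $f$ vanishes on $J$, so it has at most $k$ nonzero entries. Moreover, $\mathbf 1^Tf=-b^TTz$. Hence

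$$
\|Tb\|_2^2=\mathbb E(\mathbf 1^Tf)^2\le k\,\mathbb E\|f\|_2^2,
$$

and therefore

$$
\|b\|_2\le(1+\varepsilon)(2+\varepsilon)\nu\varepsilon\sqrt k\le3\nu\varepsilon\sqrt k . \tag{3.5}
$$

*Step 3: the residuals at an arbitrary vertex.* Fix any $J\in\mathcal T$ and write $x=x_J$, $s=s(x_J)$. Because $s$ vanishes on $J$,

$$
\sum_{i\notin J}\Big(s_i-\frac Nk\Big)^2=\|s\|_2^2-\frac{2N}k\mathbf 1^Ts+\frac{N^2}k=\|Ux\|_2^2-N\sigma+2\sigma\,b^Tx .
$$

From (3.2), (3.4), and (3.5), together with $\nu d\le N$, we get

$$
\|Ux\|_2^2\le N\sigma(1+\varepsilon)^3,\qquad|b^Tx|\le3N\varepsilon\sqrt{1+\varepsilon}.
$$

It follows that

$$
\sum_{i\notin J}\Big(s_i-\frac Nk\Big)^2\le10\,\varepsilon N\sigma\le10\,\varepsilon k\Big(\frac Nk\Big)^2\le\frac1{20}\Big(\frac Nk\Big)^2 .
$$

Thus $0.77\,N/k\le s_i\le1.23\,N/k$ for all $i\notin J$.

Lemma 2.7 now applies with $\lambda=0.77\,N/k>1$, so $U$ is of some product type $(m_1,\dots,m_k)$. By (3.1) and Proposition 2.8,

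$$
D(d,k)\ge\cos^{-2}\varphi\ge\mathbb E\|x_J\|_2^2\ge\sum_{\ell=1}^km_\ell^2\ge D(d,k).
$$

All of these inequalities are equalities. Hence the $m_\ell$ are as even as possible, and the equality case of Proposition 2.8 completes the proof. ∎

## 4. Circumradius and inradius

The circumradius $R$ and the inradius $r$ of a simplex in $\mathbb R^d$ satisfy $R\ge dr$; see [10]. The free center $c$ in Theorem 2.6 lets us extend this inequality to all polytopes, without assuming that the two balls are concentric.

**Corollary 4.1.** *Let $K\subset\mathbb R^d$ be a $d$-dimensional polytope with $d+k$ vertices or with $d+k$ facets. Then*

$$
\frac Rr\ge\frac d{\sqrt k}.
$$

*Equality holds if and only if $k$ divides $d$ and $K$ is similar to the convex hull of an orthogonal sum of $k$ regular simplices of dimension $d/k$ (in the case of vertices) or to its polar (in the case of facets).*

*Proof.* Place the origin at the center of a largest ball in $K$, and let $c$ be the center of the smallest ball containing $K$.

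In the case of vertices, scale so that $R=1$ and take $Q=K$. Then $\|u_i-c\|_2\le1$ and $\|x_J\|_2\le1/r$, so (2.5) gives $r^{-2}\ge d^2/k$.

In the case of facets, scale so that $r=1$ and take $P=K$. Then $\|u_i\|_2\le1$. Since $\mathbb E[x_J]=0$, we get

$$
\frac{d^2}k\le\mathbb E\|x_J\|_2^2\le\mathbb E\|x_J-c\|_2^2\le R^2 .
$$

In both cases, equality forces equality in (2.5), and Corollary 2.9 identifies $K$. The polytopes listed in the statement lie between concentric balls whose radii have the ratio $d/\sqrt k$, so they attain equality. ∎

The numbers of vertices and facets are affine invariants. Hence every polytope in Corollary 4.1 has Banach–Mazur distance at least $d/\sqrt k$ from the Euclidean ball, and the constant in Tikhomirov's theorem [18] can be taken equal to one. In particular, no polytope with $2d$ vertices is closer to the ball than the cross-polytope, and no polytope with $2d$ facets is closer than the cube.

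## 5. The vertex index

The *vertex index* of an origin-symmetric convex body $K$ with norm $\|\cdot\|_K$ is

$$
\operatorname{vein}(K)=\inf\Big\{\sum_i\|u_i\|_K:\ K\subseteq\operatorname{conv}\{u_1,\dots,u_N\}\Big\},
$$

where the number $N$ of points is arbitrary. It was introduced by Bezdek and Litvak [2] in connection with the illumination problem.

Let $B_p^d$ denote the unit ball of $\|\cdot\|_p$. The points $\pm\sqrt d\,e_j$ show that $\operatorname{vein}(B_2^d)\le2d^{3/2}$. Bezdek and Litvak conjectured that equality holds and proved this for $d=2,3$. In general dimension, Gluskin and Litvak [11] obtained the lower bound $\sqrt3\,d^{3/2}$. A different choice of the weights in Lemma 2.5 closes the gap.

**Theorem 5.1.** *Let $u_1,\dots,u_N$ be nonzero vectors whose convex hull contains $B_2^d$. Then*

$$
\sum_{i=1}^N\|u_i\|_2\ge2d^{3/2},
$$

*with equality if and only if the $u_i$ are the $2d$ vertices of a regular cross-polytope circumscribed about $B_2^d$. In particular, $\operatorname{vein}(B_2^d)=2d^{3/2}$.*

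*Proof.* We apply Lemma 2.5 with $c=0$, $\beta=1/2$, and $w_i=2\|u_i\|_2$. Since $(\xi_i-1/2)^2=1/4$ for every outcome, this gives

$$
\sum_{i=1}^N\|u_i\|_2=2\operatorname{tr}\Sigma^{-1/2}+\frac12\sum_{i=1}^N\|u_i\|_2\,\mathbb E\Big(2\xi_i-1-\frac{\langle u_i,z\rangle}{\|u_i\|_2}\Big)^2 . \tag{5.1}
$$

The inclusion $B_2^d\subseteq Q$ implies $P\subseteq B_2^d$, and hence $\operatorname{tr}\Sigma\le1$. By the strict convexity of $t\mapsto t^{-1/2}$,

$$
\operatorname{tr}\Sigma^{-1/2}\ge d\Big(\frac{\operatorname{tr}\Sigma}d\Big)^{-1/2}\ge d^{3/2},
$$

with equality only for $\Sigma=\mathsf{Id}/d$. Together with (5.1), this proves the inequality.

If equality holds, then $\Sigma=\mathsf{Id}/d$ and

$$
2\xi_i-1=\sqrt d\,\frac{\langle u_i,x_J\rangle}{\|u_i\|_2}
$$

for all $i$ and all $J\in\mathcal T$. Taking expectations gives $\mathbb E[\xi_i]=1/2$, so $N=2d$. Choosing $J$ with $i\in J$ gives $\|u_i\|_2=\sqrt d$. The unit vectors $u_i/\sqrt d$ then have $\cos\varphi\ge1/\sqrt d$, and Corollary 3.2 shows that they form a regular cross-polytope. The converse is clear. ∎

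Theorem 5.1 determines the vertex index of further balls. It also applies to coverings by any number of caps of different sizes.

**Corollary 5.2.**

1. *For $1\le p\le2$, we have $\operatorname{vein}(B_p^d)=2d^{2-1/p}$.*
2. *If closed caps of radii $\varphi_1,\dots,\varphi_N<\pi/2$ cover the unit sphere of $\mathbb R^d$, then $\sum_i1/\cos\varphi_i\ge2d^{3/2}$.*

*Proof.* The ball $B_p^d$ contains $d^{1/2-1/p}B_2^d$, and $\|u\|_p\ge\|u\|_2$. So Theorem 5.1 gives the lower bound in the first statement. It is attained by the points $\pm d^{1-1/p}e_j$.

For the second statement, let $u_i$ be the centers of the caps. Every unit vector $\theta$ satisfies $\langle u_i/\cos\varphi_i,\theta\rangle\ge1$ for some $i$. Hence the convex hull of the points $u_i/\cos\varphi_i$ contains $B_2^d$, and Theorem 5.1 applies. ∎

## 6. Conclusions

Drawing indices from the facets of a polytope shares a feature with ARP: the interpolant has a second moment that can be written down exactly. The resulting formula proves that the cross-polytope gives the best covering by $2d$ caps in every dimension. It also determines the optimal covering by $d+k$ caps when $k$ divides $d$ or $d\ge(10k)^4$, and the same computation yields the vertex index of the Euclidean ball.

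The conjecture (1.3) remains open when $k\ge3$ does not divide $d$ and $d<(10k)^4$. By Proposition 2.8, a counterexample could not be of product type. A second open question is computational. ARP needs only row norms, whereas Algorithm 2.1 involves the weights $\omega$, and we do not know whether an equally simple pivoting rule finds a vertex satisfying $\|x_J\|_2^2\ge d^2/k$.
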